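\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{cor}[thm]{Corollary}
 \newtheorem{prop}[thm]{Proposition}
 \newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
 \newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
 \newtheorem{rem}[thm]{Remark}
 \newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calz}{\mathcal{Z}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\sfe}{\mathsf{E}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\ve}{\varepsilon}
\newcommand{\defeq}{\coloneqq}
\newcommand{\act}{\curvearrowright}

\begin{document}

\title{Inner amenability and percolation at the uniqueness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

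\begin{abstract}
We show that on every Cayley graph of a non-amenable, inner amenable group, Bernoulli bond percolation fails to have a unique infinite cluster at the uniqueness threshold $p_u$. In particular $p_u<1$.
More generally, if a non-amenable Cayley graph has a unique infinite cluster at $p_u$, then the group is properly proximal.
The same method gives non-uniqueness at $p_u$ for non-amenable lattices in products of non-compact locally compact groups, and completes the case of higher rank lattices.
\end{abstract}

\maketitle

\section{Introduction}

In Bernoulli bond percolation on a Cayley graph of a finitely generated group $\Gamma$, each edge is kept independently with probability $p$, and the components of the resulting graph are called \textit{clusters}.
The \textit{uniqueness threshold} $p_u$ is the infimum of those $p$ for which there is almost surely exactly one infinite cluster, and uniqueness holds for all $p>p_u$ (\cite{hps}).
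Two problems on this threshold go back to Benjamini-Schramm \cite{bs}: to decide when $p_u<1$, and to decide whether uniqueness holds at $p_u$ itself.
Non-uniqueness at $p_u$ implies $p_u<1$, since there is only one cluster at $p=1$.

Both problems depend on the group in a delicate way.
We have $p_u<1$ for finitely presented one-ended groups (\cite{bb}), and one-ended planar non-amenable Cayley graphs have uniqueness at $p_u$ (\cite{bs-plane}).
Uniqueness at $p_u$ fails for the product of a tree and a line (\cite{sch}), for non-amenable product graphs (\cite{peres}), for Kazhdan groups (\cite{ls}), and for non-amenable groups generated by two commuting, infinite, finitely generated subgroups (\cite{gtd}).
Hutchcroft-Pan \cite{hp} added the groups with an amenable wq-normal subgroup of exponential growth.
They call a group an \textit{obstacle to uniqueness} if a relative form of non-uniqueness holds for it inside every finitely generated overgroup, and they conjecture that an infinite, finitely generated group which is not virtually cyclic is an obstacle exactly when its first $\ell^2$-Betti number vanishes.

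A countable group is \textit{inner amenable} if it carries a conjugation-invariant mean which vanishes on finite sets (cf.\ \cite{effros}).
The first $\ell^2$-Betti number of such a group vanishes (\cite{csu}, \cite{td}), as do the higher ones (\cite{td-betti}), so the conjecture predicts non-uniqueness at $p_u$.
Gaboriau and Tucker-Drob \cite{gtd} mention, without a statement or proof, that their method covers ``most'' inner amenable groups.
In this paper we settle both problems for all non-amenable, inner amenable groups, and then for two further classes.
No finite presentation, exactness or growth condition is assumed.

The paper proceeds as follows.
Notation and the two results we need from \cite{hp} are collected in Section \ref{sec-pre}.
In Section \ref{sec-mal}, we study malnormal subgroupoids of a translation groupoid.
Our main estimate there resembles an argument of Kida and Tucker-Drob \cite[Lemma 3.11]{ktd}: on an ergodic non-amenable groupoid, a conjugation-invariant mean gives no mass to the arrows leading out of a subset of the unit space, because such mass could be turned into a translation-invariant mean.
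We prove a quantitative version of this for the arrows leading out of a malnormal subgroupoid.
It shows that for a non-amenable, inner amenable group, a malnormal subgroupoid which almost contains finitely many given group elements almost contains all of them (Theorem \ref{thm-gap}).

In Section \ref{sec-perc}, we show that uniqueness at $p_u$ produces malnormal subgroupoids which violate this conclusion.
Therefore \textit{every non-amenable, inner amenable, countable group is an obstacle to uniqueness} (Theorem \ref{thm-inner}).
When the group is finitely generated, we also obtain the bound
\[p_u\leq 1-\frac{h}{4|S|},\]
where $|S|$ is the degree and $h$ is the edge-isoperimetric constant of the Cayley graph (Corollary \ref{cor-bound}).

In Section \ref{sec-pp}, we turn to proper proximality, a strong negation of inner amenability introduced by Boutonnet-Ioana-Peterson \cite{bip}.
We prove that \textit{every finitely generated, non-amenable group which is not properly proximal is an obstacle to uniqueness} (Theorem \ref{thm-pp}).
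Thus a non-amenable group with uniqueness at $p_u$ on some Cayley graph is properly proximal (Corollary \ref{cor-pp}).
This should be compared with the theorem of Ding \cite{ding} that exact groups with positive first $\ell^2$-Betti number are properly proximal.

In Section \ref{sec-lattice}, we prove that \textit{every lattice in the product of a non-amenable locally compact group and a non-compact one is an obstacle to uniqueness} (Theorem \ref{thm-lattice}).
Combined with the known result on Kazhdan groups, this covers all higher rank lattices (Corollary \ref{cor-higher-rank}).
For cocompact irreducible lattices in $\mathit{PSL}_2(\R)\times \mathit{PSL}_2(\R)$, none of the earlier criteria applies (Example \ref{ex-hilbert}).
These theorems confirm cases of the conjecture of Hutchcroft-Pan, and we make no claim about the conjecture in general.

Several of our tools have earlier sources.
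Malnormality of the cluster partition is a form of cluster repulsion (\cite{hps}, \cite{timar}), which is also central in \cite{hp}.
The function $f$ of Lemma \ref{lem-contact} is a variant of the arrays of Chifan-Sinclair \cite{cs}.
The use of a spectral gap followed by mixing is modeled on Popa \cite{popa}, and it appears for inner amenable groups in \cite{csu} and \cite{td}, and for percolation in \cite{gtd}.
Malnormality is used to pass from relative to full proper proximality in \cite{ding}, and Section \ref{sec-lattice} is parallel to the cocycle superrigidity theorem of Bowen and Tucker-Drob \cite{btd} for lattices in products.

We discard null sets without comment, and we abbreviate probability-measure-preserving to p.m.p.


\section{Preliminaries and notation}\label{sec-pre}

Let $\Gamma$ be a group with a finite symmetric generating set $S$ not containing the identity $e$.
Its Cayley graph has the edge set $\sfe =\{ \, \{ g, gs\} \mid g\in \Gamma,\ s\in S\, \}$, on which $\Gamma$ acts from the left.
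(Parallel edges may be allowed everywhere except in Corollary \ref{cor-bound}.)
We equip $[0,1]^\sfe$ with the product of the Lebesgue measure, which gives a p.m.p.\ action of $\Gamma$.
An edge is \textit{$p$-open} if its coordinate is at most $p$, and the \textit{$p$-clusters} are the components of the graph of $p$-open edges.
Let $\tau_p(g,h)$ be the probability that $g$ and $h$ lie in the same $p$-cluster.
By the Harris inequality, $\tau_p(g,k)\geq \tau_p(g,h)\tau_p(h,k)$.

Let $K$ be an infinite subgroup of $\Gamma$.
A cluster is \textit{$K$-infinite} if it contains infinitely many elements of $K$.
The number of $K$-infinite $p$-clusters is almost surely constant, and $p_u(K)$ denotes the infimum of those $p$ for which it is $1$.
Then $p_u(K)>0$ and $p_u(\Gamma)=p_u$.

\begin{defn}[\cite{hp}]
A countably infinite group $K$ is an \textit{obstacle to uniqueness} if for every finitely generated group $\Gamma$ containing $K$ and every Cayley graph of $\Gamma$, the number of $K$-infinite clusters at $p_u(K)$ is different from $1$.
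\end{defn}

An infinite subgroup $H$ of $K$ is \textit{wq-normal} if for every proper subgroup $I$ of $K$ containing $H$, there is $g\in K\setminus I$ such that $gIg^{-1}\cap I$ is infinite.
We use the following two results.
For $K=\Gamma$, the first is due to Lyons-Schramm \cite{ls}.

\begin{thm}[{\cite[Section 1]{hp}}]\label{thm-hp}
The following assertions hold:
\begin{enumerate}
\item[(i)] There is almost surely a unique $K$-infinite $p$-cluster if and only if we have $\inf_{k\in K}\tau_p(e,k)>0$.
\item[(ii)] If a countable group has a wq-normal subgroup which is an obstacle to uniqueness, then the group itself is an obstacle to uniqueness.
\end{enumerate}
\end{thm}

Now let $K$ be any countable group.
It acts on $\ell^1(K)$ by left translation, and $\Prob(K)$ denotes the set of non-negative unit vectors.
For a finite subset $Q\subset K$, we set
\[\kappa(Q)\defeq \inf_{a\in \Prob(K)}\sum_{s\in Q}\Vert sa-a\Vert_1.\]
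The group $K$ is non-amenable if and only if $\kappa(Q)>0$ for some $Q$.
If $K$ is moreover finitely generated, then every finite generating set has this property.
Write each norm as a maximum over the real unit ball of $\ell^\infty(K)$, which is weak${}^*$-compact, and apply the minimax theorem.
We obtain real functions $\varphi_s\in \ell^\infty(K)$ for $s\in Q$ such that $\Vert \varphi_s\Vert_\infty \leq 1$ and
\begin{equation}\label{eqn-dual}
\sum_{s\in Q}\langle \varphi_s, sa-a\rangle \geq \kappa(Q)\Vert a\Vert_1\quad \text{for all non-negative }a\in \ell^1(K).
\end{equation}

Norms of measures are total variation norms.

\begin{lem}\label{lem-cheeger}
Let $K$ act on a standard Borel space $M$, and let $\nu$ be a probability measure on $M$.
Let $M_0\subset M$ be an invariant Borel subset which admits an equivariant Borel map $\pi \colon M_0\to \Prob(K)$.
Then for every finite subset $Q\subset K$, we have
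\[\kappa(Q)\nu(M_0)\leq \sum_{s\in Q}\Vert s\nu -\nu \Vert.\]
\end{lem}

\begin{proof}
The vector $a\defeq \int_{M_0}\pi \, d\nu$ is non-negative and has norm $\nu(M_0)$.
Since $sa-a=\int_{M_0}\pi \, d(s\nu -\nu)$, we have $\Vert sa-a\Vert_1\leq \Vert s\nu -\nu \Vert$.
\end{proof}


\section{Malnormal subgroupoids}\label{sec-mal}

In this section, $K$ is a countably infinite group and $K\act (X,\mu)$ is a p.m.p.\ action.

\subsection{Definition and the contact map}

\begin{defn}
A \textit{partition of $K$ over $X$} is a Borel family $(\sim_x)_{x\in X}$ of equivalence relations on $K$ such that $g\sim_x h$ if and only if $kg\sim_{kx}kh$.
It is \textit{malnormal} if for almost every $x$, for all distinct classes $C$, $C'$ of $\sim_x$ and all $t\in K$, the set
\[\{ \, g\in C\mid gt\in C'\, \}\]
is finite.
We call this set the set of \textit{$t$-contacts} of $(C,C')$.
\end{defn}

Giving a partition is the same as giving the subgroupoid $\{ \, (k,x)\mid k^{-1}\sim_x e\, \}$ of the translation groupoid $K\ltimes (X,\mu)$.
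We will use the language of partitions.
Let $[g]_x$ be the $\sim_x$-class of $g$, and set
\[d(g,h)\defeq \mu(\{ \, x\in X\mid [g]_x\neq [h]_x\, \}).\]
This is a left-invariant pseudometric on $K$, bounded by $1$.

Let $\calc$ be the space of pairs $(x,C)$ with $C$ a class of $\sim_x$, and let $\calz$ be the space of triples $(x,C,C')$ with $C$ and $C'$ distinct classes of $\sim_x$.
We represent each class by its first element in a fixed enumeration of $K$, so that $\calc$ and $\calz$ are standard Borel spaces.
Each carries the $\sigma$-finite measure obtained by integrating the counting measures on the fibers against $\mu$.
The group $K$ acts on both spaces diagonally and preserves these measures.

For a finite subset $B\subset K$, let $u_B\in L^2(\calc)$ be the indicator function of the set of all $(x,C)$ with $C\cap B\neq \emptyset$, and write $u_g$ for $u_{\{ g\}}$.
Then
\begin{equation}\label{eqn-u}
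ku_B=u_{kB},\quad \Vert u_B\Vert_2^2\leq |B|\quad \text{and}\quad \langle u_g,u_h\rangle =1-d(g,h).
\end{equation}

\begin{lem}\label{lem-contact}
Suppose that the partition is malnormal.
Then there is an equivariant, positive linear map $\Pi \colon L^1(\calz)\to \ell^1(K)$ which preserves the norm of non-negative functions.
There is also a map $f\colon K\times K\to \ell^1(K)$ such that for all $g,g',h,h',k\in K$,
\begin{enumerate}
\item[(a)] $kf(g,h)=f(kg,kh)$;
\item[(b)] $f(g,h)\geq 0$ and $\Vert f(g,h)\Vert_1=d(g,h)$; and
\item[(c)] $\Vert f(g,h)-f(g',h')\Vert_1\leq 2d(g,g')+2d(h,h')$.
\end{enumerate}
\end{lem}

\begin{proof}
For $z=(x,C,C')\in \calz$, take the first $t\in K$ for which $(C,C')$ has a $t$-contact, and let $\pi(z)\in \Prob(K)$ be the uniform measure on the finite set of $t$-contacts.
The $t$-contacts of $(kC,kC')$ are the left translates by $k$ of those of $(C,C')$, so $\pi$ is equivariant.
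We set $\Pi \xi \defeq \int_\calz \xi(z)\pi(z)\, dz$.

Let $\xi_{g,h}\in L^1(\calz)$ be the indicator function of $\{ \, (x,[g]_x,[h]_x)\mid [g]_x\neq [h]_x\, \}$, and set $f(g,h)\defeq \Pi \xi_{g,h}$.
Conditions (a) and (b) are immediate.
On the fiber over $x$, the difference $\xi_{g,h}-\xi_{g',h'}$ has $\ell^1$-norm at most $2$, and it vanishes if $g\sim_x g'$ and $h\sim_x h'$.
Since $\Pi$ is a contraction, condition (c) follows.
\end{proof}

\subsection{Conjugation-invariant means}

In this subsection, we fix a malnormal partition and a finite subset $Q\subset K$ with $\kappa \defeq \kappa(Q)>0$.

\begin{lem}\label{lem-F}
There are functions $F_s\colon K\to [-1,1]$ for $s\in Q$ such that for all $g,t\in K$,
\begin{align}
|F_s(gt)-F_s(g)|&\leq 2d(e,t),\label{eqn-right}\\
\kappa \, d(e,g)&\leq \sum_{s\in Q}\bigl( F_s(sg)-F_s(g)+2d(e,s)\bigr).\label{eqn-left}
\end{align}
\end{lem}

\begin{proof}
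Take $\varphi_s$ as in \eqref{eqn-dual} and set $F_s(g)\defeq \langle \varphi_s,f(e,g)\rangle$.
Inequality \eqref{eqn-right} follows from condition (c), since $d(g,gt)=d(e,t)$.
By conditions (a) and (c), we have
\[\langle \varphi_s,sf(e,g)\rangle =\langle \varphi_s,f(s,sg)\rangle \leq F_s(sg)+2d(e,s).\]
Applying \eqref{eqn-dual} to $a=f(e,g)$, we obtain \eqref{eqn-left}.
\end{proof}

\begin{thm}\label{thm-gap}
Suppose that $K$ is inner amenable.
Then
\[\sup_{k\in K}d(e,k)\leq \frac{8}{\kappa}\sum_{s\in Q}d(e,s).\]
\end{thm}

\begin{proof}
Let $m$ be a conjugation-invariant mean on $K$ which vanishes on finite sets.
Substituting $s^{-1}gs$ for $g$ gives $\int F_s(sg)\, dm(g)=\int F_s(gs)\, dm(g)$, and by \eqref{eqn-right} the latter is a number within $2d(e,s)$ of $\int F_s\, dm$.
Integrating \eqref{eqn-left}, we therefore have
\begin{equation}\label{eqn-mean}
\int_Kd(e,g)\, dm(g)\leq \frac{4}{\kappa}\sum_{s\in Q}d(e,s).
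\end{equation}

Fix $k\in K$.
By conditions (a) and (c), for every $g\in K$, we have
\[\Vert gf(e,k)-f(e,k)\Vert_1=\Vert f(g,gk)-f(e,k)\Vert_1\leq 2d(e,g)+2d(e,k^{-1}gk).\]
As $g$ leaves the finite subsets of $K$, the left hand side tends to $2\Vert f(e,k)\Vert_1=2d(e,k)$.
Since $m$ vanishes on finite sets and is conjugation-invariant, integration yields
\[2d(e,k)\leq 4\int_Kd(e,g)\, dm(g).\]
Together with \eqref{eqn-mean}, this proves the theorem.
\end{proof}

\begin{rem}
The mean $m$ defines the mean $D\mapsto \int_K\mu(\{ \, x\mid (k,x)\in D\, \})\, dm(k)$ on the groupoid $K\ltimes (X,\mu)$.
The left hand side of \eqref{eqn-mean} is the mass that it gives to the complement of our subgroupoid, so \eqref{eqn-mean} is the analogue of \cite[Lemma 3.11]{ktd}.
Note that this mean is only required to be invariant under conjugation by $K$, and not by the full group.
This matters because we will apply the theorem to Bernoulli shifts of non-amenable groups, whose groupoids are not inner amenable (\cite[Corollary 6.3]{ktd}).
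\end{rem}


\section{Percolation and inner amenable groups}\label{sec-perc}

In this section, we fix a Cayley graph of a finitely generated group $\Gamma$ and set $X\defeq [0,1]^\sfe$, with the product measure $\mu$.

\subsection{Partitions arising from clusters}

For $0\leq p<1$ and $g,h\in \Gamma$, we write $g\approx_p h$ if $g$ and $h$ lie in the same $q$-cluster for every $q>p$.
This is a partition of $\Gamma$ over $X$.
Timár \cite{timar} proved a repulsion theorem for the $p$-clusters themselves.
For $\approx_p$, the usual sprinkling argument suffices.

\begin{lem}\label{lem-sprinkle}
The partition $\approx_p$ is malnormal.
\end{lem}

\begin{proof}
Fix $y,z,t\in \Gamma$ and rational numbers $p<q<q'\leq 1$.
Condition on the set of $q$-open edges, and suppose that there are infinitely many $g$ in the $q$-cluster of $y$ such that $gt$ is in the $q$-cluster of $z$.
Then the two clusters are joined by infinitely many edge-disjoint paths whose length is the word length of $t$.
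The edges which are not $q$-open are $q'$-open independently with probability $(q'-q)/(1-q)$.
Hence almost surely one of these paths is $q'$-open, and $y$ and $z$ lie in the same $q'$-cluster.

This implication holds almost surely for all $y,z,t,q,q'$ at once.
If the $\approx_p$-classes of $y$ and $z$ have infinitely many $t$-contacts, then its hypothesis holds for every $q>p$, and thus $y\approx_p z$.
\end{proof}

\begin{prop}\label{prop-approx}
Let $K$ be an infinite subgroup of $\Gamma$, and suppose that there is almost surely a unique $K$-infinite cluster at $p_u(K)$.
Then for every finite subset $F\subset K$ and every $\delta >0$, there is a malnormal partition of $K$ over $X$ such that
\[\max_{t\in F}d(e,t)\leq \delta \quad \text{and}\quad \sup_{k\in K}d(e,k)=1.\]
\end{prop}

\begin{proof}
Put $p_*\defeq p_u(K)$, and let $D(x)$ be the unique $K$-infinite $p_*$-cluster of $x\in X$.
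We have $D(kx)=kD(x)$ for all $k\in K$.
Choose a finite subset $B\subset K$ which meets $D(x)$ with probability at least $1-\delta/3$, and order it.
We call $k\in K$ \textit{good} for $x$ if $kB$ meets $D(x)$.
In that case we set $a_x(k)\defeq kb$, where $b$ is the first element of $B$ with $kb\in D(x)$.

For $p<p_*$, define $k\sim_x k'$ if either $k=k'$, or both are good and $a_x(k)\approx_p a_x(k')$.
This is a partition of $K$ over $X$.
If $e$ and $t$ are both good, then $a_x(e)$ and $a_x(t)$ are joined by a finite $p_*$-open path.
Almost surely no coordinate of $x$ equals $p_*$, so this path is $p$-open for all $p$ close enough to $p_*$.
We can therefore fix $p<p_*$ such that $d(e,t)\leq \delta$ for all $t\in F$.

Suppose that two distinct classes have infinitely many $t$-contacts.
Neither is a singleton, so they consist of good points, and $a_x$ maps them into two distinct $\approx_p$-classes.
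For some $b,b'\in B$, infinitely many of the $t$-contacts $k$ satisfy $a_x(k)=kb$ and $a_x(kt)=ktb'$.
Those two $\approx_p$-classes then have infinitely many $b^{-1}tb'$-contacts, which contradicts Lemma \ref{lem-sprinkle}.
Hence the partition is malnormal.

Finally pick $p<q<p_*$ and put $c\defeq \min_{b\in B}\tau_q(e,b)>0$.
For $k\neq e$, the Harris inequality gives
\[1-d(e,k)\leq \sum_{b,b'\in B}\tau_q(b,kb')\leq |B|^2c^{-2}\tau_q(e,k).\]
Since $q<p_u(K)$, Theorem \ref{thm-hp} (i) shows that the infimum of the right hand side is $0$.
\end{proof}

\subsection{Non-uniqueness}

\begin{thm}\label{thm-inner}
Every countable, non-amenable, inner amenable group is an obstacle to uniqueness.
\end{thm}

\begin{proof}
Let $K$ be such a group, and choose a finite subset $Q\subset K$ with $\kappa(Q)>0$.
If $K$ were not an obstacle, then Proposition \ref{prop-approx}, applied with $F=Q$ and $\delta <\kappa(Q)/(8|Q|)$, would give a partition contradicting Theorem \ref{thm-gap}.
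\end{proof}

By Theorem \ref{thm-hp} (ii), we obtain the following:

\begin{cor}
Let $\Gamma$ be a finitely generated group with a non-amenable, inner amenable, wq-normal subgroup.
Then every Cayley graph of $\Gamma$ has $p_u<1$ and does not have a unique infinite cluster at $p_u$.
\end{cor}

When $\Gamma$ itself is inner amenable, the distance from $p_u$ to $1$ can be estimated.
Let $h$ be the infimum of $|\partial A|/|A|$ over the non-empty finite subsets $A\subset \Gamma$, where $\partial A$ is the set of edges with exactly one endpoint in $A$.

\begin{cor}\label{cor-bound}
Let $\Gamma$ be a non-amenable, inner amenable group with a finite symmetric generating set $S$.
Then its Cayley graph satisfies $p_u\leq 1-h/(4|S|)$.
\end{cor}

\begin{proof}
For every finite subset $A\subset \Gamma$, we have $\sum_{s\in S}|sA\bigtriangleup A|=2|\partial (A^{-1})|$.
Decomposing functions into their level sets, we obtain $\kappa(S)=2h$.
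Let $1-h/(4|S|)<p<1$.
The partition $\approx_p$ is malnormal and satisfies $d(e,s)\leq 1-p$ for $s\in S$.
By Theorem \ref{thm-gap},
\[\sup_{g\in \Gamma}d(e,g)\leq \frac{4|S|(1-p)}{h}<1.\]
Thus $\inf_g\tau_q(e,g)>0$ for every $q>p$, and $p_u\leq p$ by Theorem \ref{thm-hp} (i).
\end{proof}

\begin{rem}
The group $\Z$ is inner amenable and has $p_u=1$, so non-amenability cannot be omitted in these results.
We also note that the inequality $p_c<p_u$ for non-amenable Cayley graphs is proved in the recent preprint \cite{openai}, where $p_c$ is the threshold for the existence of an infinite cluster.
Granting this, non-uniqueness at $p_u$ means that there are infinitely many infinite clusters at $p_u$.
Our proofs do not use that result.
\end{rem}


\section{Proper proximality}\label{sec-pp}

Let $K$ be a countably infinite group, let $\beta K$ be its Stone-\v{C}ech compactification, and set $\partial K\defeq \beta K\setminus K$.
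The left and right translations of $K$ extend to $\beta K$ and preserve $\partial K$.
For a Radon measure $\psi$ on $\partial K$, we write $s\psi$ and $\psi t$ for its left and right translates.
By \cite[Theorem 4.3]{bip}, $K$ is \textit{properly proximal} if and only if there is no left-invariant state on the algebra of right-invariant elements of the bidual $C(\partial K)^{**}$.
We take this as the definition.

Inner amenable groups are not properly proximal (\cite[Proposition 4.11]{bip}), and proper proximality is invariant under measure equivalence and under isomorphism of group von Neumann algebras (\cite{ipr}).
Finitely generated linear groups which are neither inner amenable nor properly proximal are constructed in \cite{ma} and \cite{wang}.

\begin{thm}\label{thm-pp}
Every finitely generated, non-amenable group which is not properly proximal is an obstacle to uniqueness.
\end{thm}

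\begin{cor}\label{cor-pp}
Let $\Gamma$ be a finitely generated, non-amenable group, and suppose that some Cayley graph of $\Gamma$ has a unique infinite cluster at $p_u$ (which is the case if $p_u=1$).
Then $\Gamma$ is properly proximal, and so is every finitely generated, non-amenable, wq-normal subgroup of $\Gamma$.
\end{cor}

The corollary follows from the theorem and Theorem \ref{thm-hp} (ii).
The proof of the theorem is given in Subsection \ref{subsec-proof}.
The first half of the proof of Theorem \ref{thm-gap} carries over to this setting.
The second half does not, because the measure that replaces the mean $m$ is only almost invariant, and only under a finite set which has to be chosen before the partition.
We use instead a map from $\partial K$ which is exactly right-invariant.

\subsection{Preliminary lemmas}

\begin{lem}\label{lem-day}
Suppose that $K$ is not properly proximal.
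Let $Q\subset K$ be finite and let $\ve >0$.
Then there are a Radon probability measure $m$ on $\partial K$, a finite subset $R\subset K$, and real Radon measures $\psi_{s,t}$ and $\rho_s$ on $\partial K$ such that for every $s\in Q$,
\begin{equation}\label{eqn-day}
sm-m=\sum_{t\in R}(\psi_{s,t}t-\psi_{s,t})+\rho_s\quad \text{and}\quad \Vert \rho_s\Vert \leq \ve.
\end{equation}
\end{lem}

\begin{proof}
Let $V$ be the norm-closed span of the measures $\psi t-\psi$ in $C(\partial K)^*$.
The algebra $N$ of right-invariant elements of $C(\partial K)^{**}$ is the annihilator of $V$, and is thus the dual of $C(\partial K)^*/V$.
Extend a left-invariant state on $N$ to a state on $C(\partial K)^{**}$.
The extension is a weak${}^*$-limit of a net $(m_i)$ of Radon probability measures on $\partial K$.
For every $s\in Q$, the net $(sm_i-m_i)$ converges weakly to $0$ in $C(\partial K)^*/V$.
By Mazur's theorem, some convex combination $m$ of the $m_i$ satisfies $\mathrm{dist}(sm-m,V)<\ve$ for all $s\in Q$.
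Taking real parts, we obtain \eqref{eqn-day}.
\end{proof}

In the rest of this subsection, we fix a malnormal partition of $K$ over $(X,\mu)$.
Let $\calm$ be the set of all non-negative $w\in L^1(\calc)$ such that $\sum_Cw(x,C)\leq 1$ for almost every $x$.
This is a closed, $K$-invariant subset of $L^1(\calc)$.
We extend bounded functions on $K$ continuously to $\beta K$, and in particular we have the number $d(e,\omega)$ for $\omega \in \partial K$.

\begin{lem}\label{lem-boundary}
There is a Borel map $\partial K\to \calm$, $\omega \mapsto w^\omega$, such that for all $\omega \in \partial K$ and $k,t\in K$,
\[w^{k\omega t}=kw^\omega \quad \text{and}\quad \int_\calc w^\omega u_e\geq 1-d(e,\omega).\]
\end{lem}

\begin{proof}
For a finite subset $B\subset K$, the vectors $u_{gB}$ with $g\in K$ are bounded in $L^2(\calc)$.
Let $u_B^\omega$ be their weak limit as $g\to \omega$.
It is non-negative, increasing in $B$, and weakly continuous in $\omega$.
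Moreover $u_B^{k\omega t}=ku_{tB}^\omega$.

We check that $u_B^\omega \in \calm$.
Let $Y\subset K$ be finite, and let $n_g(x)\leq |B|$ be the number of classes of $\sim_x$ which meet both $Y$ and $gB$.
Suppose that $n_g(x)\geq 2$ for infinitely many $g$.
Then there are distinct classes $C$, $C'$ meeting $Y$ and elements $b,b'\in B$ such that $gb\in C$ and $gb'\in C'$ for infinitely many $g$.
By malnormality, this happens only on a null set.
Hence for every Borel subset $A\subset X$, bounded convergence gives
\[\int_A\sum_Cu_B^\omega(x,C)u_Y(x,C)\, d\mu(x)=\lim_{g\to \omega}\int_An_g\, d\mu \leq \mu(A).\]
Letting $Y$ increase to $K$, we see that $u_B^\omega \in \calm$.

Let $w^\omega \in \calm$ be the increasing limit of $u_B^\omega$ along a sequence of finite sets exhausting $K$.
It does not depend on the sequence, and therefore $w^{k\omega t}=kw^\omega$.
The integral of $w^\omega$ over a set of finite measure is a limit of continuous functions of $\omega$.
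Countably many such integrals separate the points of the separable space $L^1(\calc)$, so the map $\omega \mapsto w^\omega$ is Borel.
The last inequality follows from $w^\omega \geq u_{\{ e\}}^\omega$ and \eqref{eqn-u}.
\end{proof}

For $w\in \calm$, set $A_w\defeq \{ \, x\in X\mid \sum_Cw(x,C)>0\, \}$.
The map $w\mapsto A_w$ into the measure algebra of $\mu$ is equivariant and Borel.
For $w,w'\in \calm$, define $w\otimes w'\in L^1(\calz)$ by
\[(w\otimes w')(x,C,C')\defeq w(x,C)w'(x,C').\]

\begin{lem}\label{lem-bad}
Suppose that $K$ is a subgroup of $\Gamma$ and $X=[0,1]^\sfe$, as in Section \ref{sec-perc}.
Then each of the $K$-invariant Borel sets
\[\calm_1\defeq \{ \, w\in \calm \mid 0<\mu(A_w)<1\, \} \quad \text{and}\quad \calm_2\defeq \{ \, (w,w')\in \calm^2\mid w\otimes w'\neq 0\, \}\]
admits an equivariant Borel map into $\Prob(K)$.
\end{lem}

\begin{proof}
For $\calm_2$, we normalize the vector $\Pi(w\otimes w')$, where $\Pi$ is the map in Lemma \ref{lem-contact}.

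For $\calm_1$, we use the orthogonal decomposition $L^2(X)=\bigoplus_JL^2_J$, where $J$ runs through the finite subsets of $\sfe$, and $L_J^2$ is the tensor product of the spaces of mean-zero functions of the coordinates in $J$.
Each $k\in K$ maps $L_J^2$ onto $L_{kJ}^2$.
Choose a $K$-equivariant map $r\colon \Gamma \to K$.
For $J\neq \emptyset$, let $\theta_J\in \Prob(K)$ be the image under $r$ of the uniform measure on the set of endpoints of the edges in $J$.
If $0<\mu(A)<1$, then the components $a_J$ of the indicator function $1_A$ with $J\neq \emptyset$ do not all vanish.
The normalization of $\sum_{J\neq \emptyset}\Vert a_J\Vert_2^2\, \theta_J$ depends continuously and equivariantly on $A$.
We apply this to $A=A_w$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-pp}}\label{subsec-proof}

Let $K$ be a finitely generated, non-amenable group which is not properly proximal, and suppose that it is not an obstacle to uniqueness.
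Let $Q$ be a finite generating set of $K$, put $\kappa \defeq \kappa(Q)>0$, and choose $0<\ve \leq 0.01$ with $|Q|\ve /\kappa \leq 0.01$.
Take $m$, $R$, $\psi_{s,t}$ and $\rho_s$ as in Lemma \ref{lem-day}.
We then choose $\delta >0$ so small that
\[\frac{2\delta}{\kappa}\Biggl( |Q|+\sum_{s\in Q,\, t\in R}\Vert \psi_{s,t}\Vert \Biggr) \leq 0.01.\]
By Proposition \ref{prop-approx}, there is a malnormal partition of $K$ over $X=[0,1]^\sfe$ such that $d(e,t)\leq \delta$ for all $t\in Q\cup R$, and $\sup_kd(e,k)=1$.

Inequalities \eqref{eqn-right} and \eqref{eqn-left} extend by continuity to all $g\in \beta K$.
By \eqref{eqn-day} and \eqref{eqn-right}, we have
\[\int F_s\, d(sm-m)\leq 2\delta \sum_{t\in R}\Vert \psi_{s,t}\Vert +\ve.\]
Integrating \eqref{eqn-left} against $m$, we obtain $\int d(e,\omega)\, dm(\omega)\leq 0.02$.

Let $\nu$ be the image of $m$ under the map $\omega \mapsto w^\omega$ of Lemma \ref{lem-boundary}.
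Since this map is right-invariant, it sends each measure $\psi_{s,t}t-\psi_{s,t}$ to zero.
Therefore
\begin{equation}\label{eqn-nu}
\Vert s\nu -\nu \Vert \leq \ve \ \text{ for all }s\in Q,\quad \text{and}\quad \int_\calm \biggl( 1-\int_\calc wu_e\biggr) d\nu(w)\leq 0.02.
\end{equation}
The integrand in the second inequality is non-negative.

By a \textit{selection} we mean a Borel map $\sigma$ assigning to each $x\in X$ a class $\sigma(x)$ of $\sim_x$.
The group $K$ acts on selections by $(k\sigma)(x)=k\sigma(k^{-1}x)$.
Let $\calm_\sigma$ be the Borel set of all $w\in \calm$ such that for almost every $x$, the function $w(x,\cdot)$ is positive at $\sigma(x)$ and zero elsewhere.
Then $k\calm_\sigma =\calm_{k\sigma}$, and the sets $\calm_\sigma$ for distinct selections are disjoint.

\begin{claim}
There is a selection $\sigma$ with $\nu(\calm_\sigma)\geq 0.92$.
\end{claim}

\begin{proof}
By \eqref{eqn-nu}, we have $\nu(\{ 0\})\leq 0.02$ and $\Vert s(\nu \times \nu)-\nu \times \nu \Vert \leq 2\ve$ for all $s\in Q$.
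Lemmas \ref{lem-cheeger} and \ref{lem-bad} give $\nu(\calm_1)\leq 0.01$ and $(\nu \times \nu)(\calm_2)\leq 0.02$.
Hence the set of pairs $(w_0,w)$ satisfying
\begin{equation}\label{eqn-good}
\mu(A_{w_0})=\mu(A_w)=1\quad \text{and}\quad w_0\otimes w=0
\end{equation}
has measure at least $1-2(0.02+0.01)-0.02=0.92$.
By Fubini's theorem, there is $w_0$ for which the set of all $w$ satisfying \eqref{eqn-good} has $\nu$-measure at least $0.92$.
For each such $w$ and almost every $x$, the functions $w_0(x,\cdot)$ and $w(x,\cdot)$ are non-zero, and $w_0(x,C)w(x,C')=0$ whenever $C\neq C'$.
Both are therefore supported on one and the same class.
This class $\sigma(x)$ is determined by $w_0$, and $w\in \calm_\sigma$.
\end{proof}

For $s\in Q$, we have $\nu(\calm_{s\sigma})\geq \nu(\calm_\sigma)-\ve \geq 0.91$.
Thus $\calm_{s\sigma}$ meets $\calm_\sigma$, and $s\sigma =\sigma$.
Since $Q$ generates $K$, the selection $\sigma$ is $K$-invariant, and the number $\alpha \defeq \mu(\{ \, x\mid k\notin \sigma(x)\, \})$ does not depend on $k\in K$.
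Every $w\in \calm_\sigma$ satisfies $\int_\calc wu_e\leq 1-\alpha$, so \eqref{eqn-nu} gives $0.92\, \alpha \leq 0.02$.
It follows that $d(e,k)\leq 2\alpha <0.05$ for all $k\in K$.
This contradicts $\sup_kd(e,k)=1$, and the proof is complete.\qed


\section{Lattices in product groups}\label{sec-lattice}

Lattices in semisimple groups are properly proximal (\cite{bip}), so they are not covered by Section \ref{sec-pp}.
However, in a product $G_1\times G_2$, each element of $G_2$ is fixed under conjugation by $G_1$.
We can thus run the proof of Theorem \ref{thm-gap} in the ambient group, with point masses in place of the mean.

\begin{thm}\label{thm-lattice}
Let $G_1$ and $G_2$ be locally compact, second countable groups such that $G_1$ is non-amenable and $G_2$ is non-compact.
Then every lattice $K$ in $G\defeq G_1\times G_2$ is an obstacle to uniqueness.
\end{thm}

\begin{proof}
We regard $G_1$ and $G_2$ as subgroups of $G$.
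Since $G_1$ is non-amenable, there are a finite subset $Q\subset G_1$ and $\kappa >0$ such that
\begin{equation}\label{eqn-reiter}
\sum_{s\in Q}\Vert sa-a\Vert_1\geq \kappa \Vert a\Vert_1
\end{equation}
for all non-negative $a\in L^1(G_1)$, where $G_1$ acts by left translation.
Integrating out $G_2$, we see that the same holds for all non-negative $a\in L^1(G)$.

Choose a Borel set $D$ with $G=\bigsqcup_{k\in K}kD$, and normalize the Haar measure of the unimodular group $G$ so that $D$ has measure $1$.
Define $\lambda \colon G\to K$ by $g\in \lambda(g)D$.
Let $I\colon \ell^1(K)\to L^1(G)$ be the $K$-equivariant isometry sending the point mass at $k$ to $1_{kD}$.

Consider any malnormal partition of $K$, and let $f$ be as in Lemma \ref{lem-contact}.
For $g,h\in G$, we set
\begin{align*}
\tilde{d}(g,h)&\defeq \int_Dd(\lambda(yg),\lambda(yh))\, dy,\\
\tilde{f}(g,h)&\defeq \int_Dy^{-1}I\bigl( f(\lambda(yg),\lambda(yh))\bigr)\, dy\in L^1(G).
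\end{align*}
Both integrands are unchanged when $y$ is multiplied on the left by an element of $K$.
The integrals may therefore be taken over $K\backslash G$, whose measure is invariant under right multiplication.
It follows that $\tilde{d}$ is a left-invariant pseudometric on $G$, and that $\tilde{d}$ and $\tilde{f}$ satisfy conditions (a)--(c) of Lemma \ref{lem-contact} with $G$ in place of $K$.
We put
\[\eta \defeq \frac{4}{\kappa}\sum_{s\in Q}\tilde{d}(e,s).\]

\begin{claim}\label{claim-tilde}
We have $\tilde{d}(e,g)\leq 3\eta$ for all $g\in G$.
\end{claim}

\begin{proof}
Let $g_1\in G_1$ and $g_2\in G_2$.
Since $g_1$ and $g_2$ commute, conditions (a) and (c) give
\begin{align*}
\Vert g_1\tilde{f}(e,g_2)-\tilde{f}(e,g_2)\Vert_1&=\Vert \tilde{f}(g_1,g_2g_1)-\tilde{f}(e,g_2)\Vert_1\leq 4\tilde{d}(e,g_1),\\
\Vert g_2\tilde{f}(e,g_1)-\tilde{f}(e,g_1)\Vert_1&=\Vert \tilde{f}(g_2,g_1g_2)-\tilde{f}(e,g_1)\Vert_1\leq 4\tilde{d}(e,g_2).
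\end{align*}
By \eqref{eqn-reiter} and the first inequality with $g_1\in Q$, we have $\tilde{d}(e,g_2)\leq \eta$ for all $g_2\in G_2$.
As $g_2$ leaves the compact subsets of $G_2$, the left hand side of the second inequality tends to $2\tilde{d}(e,g_1)$.
Hence $\tilde{d}(e,g_1)\leq 2\eta$, and $\tilde{d}(e,g_1g_2)\leq 3\eta$.
\end{proof}

\begin{claim}\label{claim-descend}
We have $d(e,k)\leq 12\eta$ for all $k\in K$.
\end{claim}

\begin{proof}
We induce the representation of $K$ on $L^2(\calc)$ to $G$.
The induced space consists of the Borel maps $V\colon G\to L^2(\calc)$ such that $V(ky)=kV(y)$ for $k\in K$ and $\int_D\Vert V(y)\Vert_2^2\, dy<\infty$, and $G$ acts on it by $(gV)(y)=V(yg)$.
By \eqref{eqn-u} and Claim \ref{claim-tilde}, the vector $V(y)\defeq u_{\lambda(y)}$ satisfies $\Vert gV-V\Vert^2=2\tilde{d}(e,g)\leq 6\eta$ for all $g\in G$.
The element $V_0$ of least norm in the closed convex hull of the orbit of $V$ is $G$-invariant, and $\Vert V_0-V\Vert^2\leq 6\eta$.
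The map $V_0$ is then almost everywhere equal to a $K$-invariant vector $v\in L^2(\calc)$.
Since $V=u_e$ on $D$, we have $\Vert u_e-v\Vert_2^2\leq 6\eta$.
Thus
\[2d(e,k)=\Vert ku_e-u_e\Vert_2^2\leq 4\Vert u_e-v\Vert_2^2\leq 24\eta.\qedhere\]
\end{proof}

Put $\delta \defeq \kappa /(100|Q|)$.
Choose a finite subset $F\subset K$ such that for every $s\in Q$, the set $\{ \, y\in D\mid \lambda(ys)\notin F\, \}$ has measure at most $\delta$.
If $K$ were not an obstacle to uniqueness, then Proposition \ref{prop-approx} would give a malnormal partition with $d(e,t)\leq \delta$ for all $t\in F$ and $\sup_kd(e,k)=1$.
For this partition, we have $\tilde{d}(e,s)\leq 2\delta$ for all $s\in Q$, and hence $12\eta \leq 96|Q|\delta /\kappa <1$.
This contradicts Claim \ref{claim-descend}.
\end{proof}

The theorem applies, for example, to all lattices in the product of the automorphism groups of two regular trees of degree at least $3$.
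It also gives the following:

\begin{cor}\label{cor-higher-rank}
Let $G=G_1\times \cdots \times G_n$, where each $G_i$ is the group of points of a connected, almost simple, isotropic algebraic group over a local field, and suppose that the sum of the ranks is at least $2$.
Then every lattice in $G$ is an obstacle to uniqueness.
In particular, if the lattice is finitely generated, then none of its Cayley graphs has a unique infinite cluster at $p_u$.
\end{cor}

\begin{proof}
Each $G_i$ is non-amenable, so Theorem \ref{thm-lattice} applies if $n\geq 2$.
If $n=1$, then the lattice is an infinite Kazhdan group, and such groups are obstacles to uniqueness by \cite[Section 1]{hp}.
\end{proof}

\begin{ex}\label{ex-hilbert}
Let $K$ be a cocompact irreducible lattice in $\mathit{PSL}_2(\R)\times \mathit{PSL}_2(\R)$.
Then $K$ has the Haagerup property, so no infinite subgroup of $K$ has relative property (T).
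Each projection embeds $K$ in $\mathit{PSL}_2(\R)$, so centralizers of non-trivial elements are abelian, and no non-amenable subgroup is generated by two commuting infinite subgroups.
Since $K$ acts properly and cocompactly on a product of hyperbolic planes, its amenable subgroups are virtually abelian and undistorted, and none of them has exponential growth inside $K$.
Thus the criteria of \cite{ls}, \cite{gtd} and \cite{hp} do not apply to $K$.
By Theorem \ref{thm-lattice}, every Cayley graph of $K$ has non-uniqueness at $p_u$.
This is in contrast with the planar Cayley graphs of cocompact lattices in a single copy of $\mathit{PSL}_2(\R)$ (\cite{bs-plane}).
\end{ex}


\end{document}
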